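\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\CT}{\mathcal T}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fX}{\mathfrak X}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
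\newtheorem{defn}[thm]{Definition}
\newtheorem*{Cstat}{Statement $\CC(n,m)$}
\numberwithin{equation}{section}

\begin{document}

\title[Converse Theorem with Unramified Twists]{On the Converse Theorem for $\GL_n$ with Unramified Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the converse theorem for $\GL_n$ over a number field, $n\geq 3$, needs only twists which are unramified at every finite place and have rank at most $[\frac n2]+1$. For such twists the best previous bound was $n-1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field, with ring of integers $\fo$ and ring of adeles $\BA$. Put $G_n:=\GL_n$, and let $\pi=\otimes\pi_v$ be an irreducible admissible representation of $G_n(\BA)$. We always assume that the central character of $\pi$ is trivial on $F^\times$ and that the Euler product $L(s,\pi)$ converges absolutely in some right half plane. For a unitary cuspidal automorphic representation $\tau$ of $G_j(\BA)$, the complete $L$-function $L(s,\pi\times\tau)$ is called \emph{nice} if it and $L(s,\wt\pi\times\wt\tau)$ extend to entire functions, bounded in vertical strips, which satisfy
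\[
L(s,\pi\times\tau)=\epsilon(s,\pi\times\tau)\,L(1-s,\wt\pi\times\wt\tau)\,.
\]
A converse theorem deduces automorphy from this property for a limited family of $\tau$. One may limit the rank of $\tau$ or its ramification. This paper is about limiting both.

Let $S$ be a finite set of places containing the set $S_\infty$ of archimedean places. We say that $\pi$ satisfies hypothesis $\CH^S_{\le m}$ if $L(s,\pi\times\tau)$ is nice for every unitary cuspidal representation $\tau$ of $G_j(\BA)$, $1\le j\le m$, which is unramified at all places outside $S$.

\begin{Cstat}
If $\pi$ satisfies hypothesis $\CH^S_{\le m}$, then there is an automorphic representation $\pi'$ of $G_n(\BA)$ such that $\pi'_v\cong\pi_v$ for all $v\in S$ and for all $v$ at which $\pi_v$ is unramified.
\end{Cstat}

For $n\ge3$, Cogdell and Piatetski-Shapiro proved the converse theorem under $\CH^S_{\le n-1}$ when the ring of $S$-integers has class number one \cite{CPS94}. Booker and Krishnamurthy \cite{BK16} proved it for every number field with $S=S_\infty$, that is, with twists of rank $n-1$ unramified at all finite places. The rank $n-1$ is essential to these proofs. In that rank the functional equations identify two functions on $G_n$, and one can appeal to the generation of congruence subgroups. In lower rank they identify only certain Fourier coefficients of the two functions.

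When the twists may ramify arbitrarily outside a finite set, the rank can be lowered. Cogdell and Piatetski-Shapiro reduced it to $n-2$ in \cite{CPS99} (see also \cite{JLi20}), and \cite[Section 8, Conjecture 1]{CPS99} predicts that $[\frac n2]$ is then enough. The local analogue of this prediction is a theorem of Jacquet and Liu \cite{JLi18} and, independently, of Chai \cite{Ch19}. The two lines of work lead to the following question.

\begin{prob}\label{problem}
Does $\CC(n,m)$ hold for some $m<n-1$? Does it hold with $m$ close to $\frac n2$?
\end{prob}

To our knowledge, no case of Problem \ref{problem} was known, even for $F=\BQ$ and $\pi$ of level one. Our main result answers both questions.

\begin{thm}\label{main}
For every $n\ge3$, every number field $F$ and every $S$, Statement $\CC(n,[\frac n2]+1)$ is true.
\end{thm}

This improves \cite{CPS94} and \cite{BK16} for every $n\ge5$. It has the following consequence.

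\begin{cor}\label{cor}
Let $n\ge3$. If $\pi$ is unramified outside $S$ and satisfies hypothesis $\CH^S_{\le[\frac n2]+1}$, then $\pi$ is a cuspidal automorphic representation.
\end{cor}

For example, Hecke eigen cusp forms for $\GL_n(\BZ)$ are characterized by their twists by Hecke eigen cusp forms for $\GL_j(\BZ)$ with $j\le[\frac n2]+1$. No twist by a nontrivial Dirichlet character is needed.

The method comes from \cite{JLi18}. There, a functional equation of small rank is used again on a translated vector, and the information is carried across by Fourier inversion on one group of roots after another. This is possible because two blocks of equal size fit side by side in $G_n$. We apply the same device globally, to two blocks of size $n-m$. It turns the rank $m$ functional equation into an identity between two Fourier coefficients on which a copy of $G_2$ acts. Using that identity three times produces a new one, with an additive twist of large denominator. The new identity controls only a thin set of Whittaker coefficients of a certain function on $G_m$. But when $m>\frac n2$ this set is large enough to separate cuspidal representations by strong multiplicity one. In this way the functional equations for ramified twists are deduced from the unramified ones. A last use of the copy of $G_2$ gives automorphy.

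Other ingredients have the following sources. The global framework, and the use of local conditions together with weak approximation, are due to Cogdell and Piatetski-Shapiro. The exchange of roots goes back to \cite{JPSS83}; see \cite[Section 7.1]{GRS11} for a general form, and \cite{GGS17} for its organization by a moving grading. The matrix identity producing additive twists is of the kind used by Weil \cite{W67}. Our separation argument is the linear independence of multiplicative functions, as in \cite{KMP06}. Lemma \ref{new} is close to the test vector computation of \cite{BKL20}.

We do not know whether $[\frac n2]+1$ can be lowered. For $n=2$ and $F=\BQ$, the rank $\frac n2$ would give a converse theorem without twists, which is known only in special cases (see \cite{CF95}, \cite{BLZ26}).

Section 2 recalls Whittaker models and Rankin--Selberg integrals. In Section 3 we reduce Theorem \ref{main} to Propositions \ref{propA} and \ref{propB}, which are proved in Sections 4 and 5.

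\section{Whittaker models and Rankin--Selberg convolution}

From now on $n\ge3$ and
\[
m=[\tfrac n2]+1\,,\qquad r=n-m\,,\qquad d=m-r\,.
\]
Thus $r\ge1$ and $d\ge1$. We embed $G_j$ in the upper left corner of larger groups and write $H=G_m$. The standard column vectors are $e_i$ and the elementary matrices are $E_{i,j}$. For a finite place $v$, the symbols $\fo_v,\fp_v,\varpi_v,q_v$ have their usual meaning. For a set $\Omega$ of places, a subscript $\Omega$ refers to the places in $\Omega$, and a superscript $\Omega$ to the others.

\subsection{Whittaker models}

Let $N_j$ be the upper triangular unipotent subgroup of $G_j$. Fix a nontrivial character $\psi$ of $F\bs\BA$ and put $\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in N_j(\BA)$. Hypothesis $\CH^S_{\le m}$ does not depend on $\psi$. Let $P\subset G_n$ be the group of matrices with last row $(0,\dots,0,1)$, and let $Q\subset G_n$ be the stabilizer of $e_{m+1}$.

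Each $\pi_v$ is the unique irreducible quotient of an induced representation $\Xi_v$ of Langlands type, which has a Whittaker functional, unique up to a scalar \cite{CPS94}. The local factors of $\pi_v$ are by definition those of $\Xi_v$. Let $\Xi=\otimes'\Xi_v$, where $\Xi_\infty$ is taken to be a smooth Fr\'echet representation of moderate growth. We write $W_\xi$ for the Whittaker function of a local or global vector $\xi$. For finite $v$, the restrictions of the $W_\xi$ to $P(F_v)$ include all smooth functions which transform under $N_n(F_v)$ by $\psi$ and have compact support modulo $N_n(F_v)$ \cite{BZ77}.

Let $T$ be the finite set of places outside $S$ at which $\pi$ or $\psi$ is ramified. For $v\notin S$, choose $\partial_v$ so that $x\mapsto\psi_v(\partial_vx)$ has conductor $\fo_v$, with $\partial_v=1$ for $v\notin T$. Put
\[
K_v=\diag(\partial_v^{n-1},\dots,\partial_v,1)\;G_n(\fo_v)\;\diag(\partial_v^{n-1},\dots,\partial_v,1)^{-1}\,.
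\]
For $v\notin S\cup T$, let $\xi_v^\circ$ be the $K_v$-fixed vector whose Whittaker function $W^\circ$ takes the value $1$ at $I_n$. By \cite{Sh76}, $W^\circ(\varpi^\mu)$ vanishes unless $\mu$ is dominant, and in that case
\begin{equation}\label{shintani}
W^\circ(\varpi^\mu)=\delta_n^{1/2}(\varpi^\mu)\,s_\mu(\alpha_1,\dots,\alpha_n)\,.
\end{equation}
Here $\delta_n$ is the modulus character of the Borel subgroup, $s_\mu$ is the Schur function, and the $\alpha_i$ are the Satake parameters of $\pi_v$. For $v\in T$, let $\xi_v^\circ$ be a vector fixed by $P(F_v)\cap K_v$ whose Whittaker function is $1$ at $I_n$. To get one, average over $P(F_v)\cap K_v$ a vector whose Whittaker function on $P(F_v)$ is $uk\mapsto\psi(u)$ on $N_n(F_v)(P(F_v)\cap K_v)$ and zero elsewhere. Put $\xi^\circ=\otimes_{v\notin S}\xi_v^\circ$.

A \emph{functional} is a linear form $D$ on $\Xi$ which is continuous on $\Xi_\infty\otimes\zeta$ for every vector $\zeta$ at the finite places. We write $(D\circ g)(\xi)=D(g\xi)$. Let $\CN$ be a unipotent $F$-subgroup of $G_n$, equipped with a character $\chi$ of $\CN(F)\bs\CN(\BA)$. If $D$ is invariant under $\CN(F)$, put
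\[
D^\CN(\xi)=\int_{\CN(F)\bs\CN(\BA)}D(u\xi)\,\ol\chi(u)\,du\,,
\]
the quotient having volume $1$. For $\CN\subset N_n$ the character is $\psi$ unless stated otherwise. If $\gamma\in G_n(F)$ normalizes $\CN$ and fixes $\chi$, then
\begin{equation}\label{commute}
(D\circ\gamma)^\CN=D^\CN\circ\gamma\,.
\end{equation}

\begin{defn}
Let $\Omega$ be a set of finite places and $\eta\in\Xi_\Omega$. We say that $D$ \emph{vanishes at} $\eta$, and write $D[\eta]=0$, if $D(\eta\otimes\xi)=0$ for all $\xi\in\Xi^\Omega$.
\end{defn}

\begin{lem}\label{further}
Let $\CN$ be normal in $\CN'$, and let the character of $\CN$ be the restriction of that of $\CN'$. If $D$ is invariant under $\CN'(F)$ and $D^\CN[\eta]=0$, then $D^{\CN'}[\eta]=0$.
\end{lem}

\begin{proof}
The continuous function $u\mapsto D^\CN(u(\eta\otimes\xi))$ on $\CN'(\BA)$ is left invariant under $\CN'(F)$ and vanishes on $\CN'(\BA^\Omega)$. Since $\Omega$ contains no archimedean place, it is zero by strong approximation. Now use $D^{\CN'}=(D^\CN)^{\CN'}$.
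\end{proof}

Following Cogdell and Piatetski-Shapiro, put
\[
U(\xi)=\sum_{\gamma\in N_n(F)\bs P(F)}W_\xi(\gamma)\,,\qquad
V(\xi)=\sum_{\gamma\in\sigma_m^{-1}N_n(F)\sigma_m\bs Q(F)}W_\xi(\sigma_m\gamma)\,,
\]
where
\[
\sigma_m=\begin{pmatrix}0&1&0\\ I_m&0&0\\ 0&0&I_{r-1}\end{pmatrix}.
\]
The series converge absolutely, so $U$ and $V$ are functionals by the Banach--Steinhaus theorem. They are invariant under $P(F)$ and $Q(F)$ respectively, both are invariant under rational scalar matrices, and $U^{N_n}(\xi)=W_\xi(I_n)$ (see \cite{CPS94}, \cite[Section 2]{JLi20}).

Let $Y\subset P\cap Q$ be the unipotent radical of the standard parabolic subgroup of type $(m+1,1,\dots,1)$. We set
\[
\Delta=U-V\,,\qquad f_\xi(h)=\Delta^Y(h\xi)\,,\quad h\in H(F)\bs H(\BA)\,.
\]

\subsection{Rankin--Selberg convolution}

Let $\omega_j$ be the antidiagonal permutation matrix of size $j$, let $\omega_{n,m}=\diag(I_m,\omega_r)$, and for a Whittaker function $W$ on $G_j$ put $\wt W(g)=W(\omega_j\,{}^tg^{-1})$. Let $\tau_v$ be an irreducible generic representation of $H(F_v)$, and let $W'_w$ be the $\ol\psi$-Whittaker function of $w\in\tau_v$. For $\xi\in\Xi_v$ define
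\begin{align*}
\Psi(s,\xi,w)&=\int W_\xi(h)W'_w(h)\,|\det h|^{s-\frac r2}\,dh\,,\\
\wt\Psi(s,\xi,w)&=\iint\wt W_\xi\left(\begin{pmatrix}h&0&0\\ x&I_{r-1}&0\\ 0&0&1\end{pmatrix}\omega_{n,m}\right)\wt{W'_w}(h)\,|\det h|^{1-s-\frac r2}\,dx\,dh\,,
\end{align*}
with $h\in N_m(F_v)\bs H(F_v)$ and $x\in M_{(r-1)\times m}(F_v)$. The next theorem holds for any pair of ranks $n>m$.

\begin{thm}[\cite{JPSS83}, \cite{J09}]\label{local}
The integrals $\Psi$ and $\wt\Psi$ converge in a right and a left half plane respectively, and continue meromorphically.
\begin{enumerate}
\item The ratio $\Psi(s,\xi,w)/L(s,\pi_v\times\tau_v)$ is entire. For finite $v$ it lies in $\BC[q_v^{\pm s}]$, and it equals $1$ for normalized unramified data. For archimedean $v$, $\Psi$ is bounded at infinity in vertical strips.
\item With $\omega_{\tau_v}$ the central character,
\[
\frac{\wt\Psi(s,\xi,w)}{L(1-s,\wt\pi_v\times\wt\tau_v)}=\omega_{\tau_v}(-1)^{n-1}\epsilon(s,\pi_v\times\tau_v,\psi_v)\frac{\Psi(s,\xi,w)}{L(s,\pi_v\times\tau_v)}\,.
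\]
\end{enumerate}
\end{thm}

Write $H(\BA)=H^1\times A$, where $H^1$ is defined by $|\det h|=1$ and $A$ is the group of positive real scalars, embedded diagonally at the archimedean places. The following facts use only the gauge estimates for Whittaker functions and an unfolding. They require no hypothesis on $L$-functions.

\begin{prop}[{\cite{CPS94}, \cite[Section 2]{CPS99}, \cite[Section 5]{C07}}]\label{unfold}
For $t\in A$, the functions $h\mapsto U^Y(ht\xi)$ and $h\mapsto V^Y(ht\xi)$ are rapidly decreasing on $H(F)\bs H^1$. Let $\varphi$ be an automorphic form on $H(\BA)$ in an irreducible generic representation. Then
\[
\int_{H(F)\bs H(\BA)}U^Y(h\xi)\varphi(h)|\det h|^{s-\frac r2}dh\,,\qquad
\int_{H(F)\bs H(\BA)}V^Y(h\xi)\varphi(h)|\det h|^{s-\frac r2}dh
\]
converge absolutely for $\mathrm{Re}(s)\gg0$ and $\mathrm{Re}(s)\ll0$ respectively. They unfold to the adelic integrals $\Psi$ and $\wt\Psi$, formed with the Whittaker coefficient of $\varphi$. For pure tensors these are $\prod_v\Psi(s,\xi_v,\varphi_v)$ and $\prod_v\wt\Psi(s,\xi_v,\varphi_v)$.
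\end{prop}

The two integrals are the Mellin transforms on $A$ of
\[
u(t)=|\det t|^{-\frac r2}\int_{H(F)\bs H^1}U^Y(ht\xi)\varphi(ht)\,dh
\]
and of the function $\wt u(t)$ defined in the same way with $V$. We call the pair $(\xi,\varphi)$ \emph{null} if $u=\wt u$. This means that $f_\xi$ integrates to zero against $\varphi$ on $H(F)\bs H^1t$ for every $t$.

We end the section with two lemmas. The first is the usual inversion of the integral representation, and is the only place where the hypothesis of Theorem \ref{main} enters its proof.

\begin{lem}\label{start}
If $\pi$ satisfies $\CH^S_{\le m}$, then $f_\xi=0$ for all $\xi\in\Xi_S\otimes\xi^\circ$.
\end{lem}

\begin{proof}
By continuity we may take $\xi$ to be a pure tensor. Pseudo-Eisenstein series attached to cuspidal data, including cusp forms, are dense in $L^2(H(F)\bs H^1)$ \cite[II.1]{MW95}. It is therefore enough to show that $(\xi,\varphi)$ is null when $\varphi$ is a cusp form, or an Eisenstein series induced from $\tau_1|\det|^{s_1}\otimes\cdots\otimes\tau_l|\det|^{s_l}$, with $\tau_i$ unitary cuspidal and $(s_i)$ in the domain of convergence. By continuity in $(s_i)$ we may assume that the induced representation $\tau$ is irreducible at every place. We may also take $\varphi$ to be a pure tensor.

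For $v\notin S$ the function $f_\xi$ is right invariant under $H(F_v)\cap K_v$, a conjugate of $H(\fo_v)$. So the pair is null unless all the $\tau_i$ are unramified outside $S$. In that case $L(s,\pi\times\tau)=\prod_iL(s+s_i,\pi\times\tau_i)$ is nice. By Theorem \ref{local} and Proposition \ref{unfold}, the Mellin transforms of $u$ and $\wt u$ continue to the same entire function. By Stirling's formula this function is $O(e^{C|s|})$ in vertical strips. It is bounded on vertical lines far to the right and far to the left, hence in every strip by the Phragm\'en--Lindel\"of principle. Mellin inversion gives $u=\wt u$.
\end{proof}

\begin{lem}\label{spread}
Let $\tau$ be cuspidal and let $v$ be a finite place. Suppose that $(\xi_v\otimes\xi^v,\varphi_v\otimes\varphi^v)$ is null, with $\varphi_v\otimes\varphi^v\in\tau$, and that
\[
\Psi(s,\xi'_v,\varphi'_v)\in\BC[q_v^{\pm s}]\,\Psi(s,\xi_v,\varphi_v)\,.
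\]
Then $(\xi'_v\otimes\xi^v,\varphi'_v\otimes\varphi^v)$ is null.
\end{lem}

\begin{proof}
By Theorem \ref{local}(2), the same Laurent polynomial relates the two integrals $\wt\Psi$. Multiplying a Mellin transform by $q_v^{\pm s}$ amounts to translating the function on $A$. So the new functions $u$ and $\wt u$ are obtained from the old ones by the same linear combination of translations.
\end{proof}

\section{Proof of Theorem \ref{main}}

Since $n=d+2r$, we can divide the last $2r$ indices into two blocks,
\[
b_i=d+i\,,\qquad a_i=m+i\,,\qquad 1\le i\le r\,.
\]
Call an index \emph{admissible} if it is $b_i$ or $a_i$ with $i\ge2$. For $\kappa\in\frac12\BZ$ with $0\le\kappa\le r-1$, define degrees by
\[
\deg i=0\ \ (i\le d)\,,\qquad\deg b_i=i\,,\qquad\deg a_i=i+\kappa\,,
\]
and give $E_{i,j}$ the degree $\deg j-\deg i$. Put
\[
R_\kappa=I_n+\mathrm{span}\{E_{i,j}:\ j\text{ admissible},\ \deg j-\deg i\ge1\}\,.
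\]
This is a unipotent group. We equip it with the character
\[
\chi(u)=\psi\Big(\sum_{i=1}^{r-1}\big(u_{b_i,b_{i+1}}+u_{a_i,a_{i+1}}\big)\Big)\,,
\]
which involves only entries of degree $1$. Each $R_\kappa$ lies in the group
\[
M=\{g\in P:\ ge_{d+1}=e_{d+1}\,,\ ge_{m+1}=e_{m+1}\}\subset P\cap Q\,.
\]

The two extreme groups are the ones we need. The group $R':=R_{r-1}$ consists of the elements of $N_n$ which fix $e_1,\dots,e_{d+1}$ and $e_{m+1}$. On it $\chi=\psi$, and
\[
Y\lhd R'\lhd YN_m\,.
\]
The group $R:=R_0$ is the unipotent radical of the stabilizer of the flag $\CE_1\subset\dots\subset\CE_r$, where $\CE_j$ is spanned by $e_1,\dots,e_d$ and the $e_{b_i},e_{a_i}$ with $i\le j$. Both $R$ and its character are preserved under conjugation by the image of
\[
\iota:G_2\to G_n\,,\qquad
\iota\begin{pmatrix}g_{11}&g_{12}\\ g_{21}&g_{22}\end{pmatrix}=\begin{pmatrix}I_d&0&0\\ 0&g_{11}I_r&g_{12}I_r\\ 0&g_{21}I_r&g_{22}I_r\end{pmatrix}.
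\]
We write
\[
\nu(y)=\iota\begin{pmatrix}1&y\\0&1\end{pmatrix}\in P\,,\qquad
\ol\nu(x)=\iota\begin{pmatrix}1&0\\x&1\end{pmatrix}\in Q\,.
\]
By \eqref{commute}, $U^R$ is invariant under $\nu(F)$, and $V^R$ is invariant under $\ol\nu(F)$ and under the rational diagonal matrices in the image of $\iota$.

The next lemma passes between $R$ and $R'$. It is our global form of the Fourier inversion in \cite[Section 4]{JLi18}.

\begin{lem}\label{exchange}
Let $D$ range over the functionals invariant under $M(F)$.
\begin{enumerate}
\item For $g\in G_d(\BA^S)$, we have $D^{R'}[g\xi^\circ]=0$ if and only if $D^R[g\xi^\circ]=0$.
\item Let $\Omega$ be a finite set of finite places and $\eta'\in\Xi_\Omega$. There is $\eta\in\Xi_\Omega$, independent of $D$, such that $D^{R'}[\eta']=0$ if and only if $D^R[\eta]=0$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to compare $R_\kappa$ and $R_{\kappa+1}$ for an integer $\kappa$ with $0\le\kappa\le r-2$. Put $C=R_{\kappa+\frac12}$. Then $R_\kappa=C\fX$ and $R_{\kappa+1}=C\fX'$, where $\fX$ and $\fX'$ are the abelian groups of matrices
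\[
x=I_n+\sum_{i=1}^{r-1-\kappa}x_iE_{a_i,b_{i+\kappa+1}}\,,\qquad
x'=I_n+\sum_{i=2}^{r-\kappa}x'_iE_{b_{i+\kappa},a_i}\,.
\]
In the grading attached to $\kappa+\frac12$, these entries have degree $\frac12$. Hence $\fX$ and $\fX'$ normalize $C$ and fix $\chi|_C$. The commutator $[x,x']=xx'x^{-1}x'^{-1}$ lies in $C$, and
\begin{equation}\label{pairing}
\chi([x,x'])=\psi\Big(\sum_{i=1}^{r-1-\kappa}x_i(x'_{i+1}-x'_i)\Big)\,,\qquad x'_1:=0\,.
\end{equation}
The bilinear form here is triangular with ones on the diagonal, so it puts $\fX$ and $\fX'$ in duality. For $\gamma\in\fX'(F)$ we have
\[
D^{C\fX}(\gamma\xi)=\int_{\fX(F)\bs\fX(\BA)}D^C(x\xi)\,\chi([x,\gamma])\,dx\,.
\]
Fourier inversion therefore gives
\begin{equation}\label{inversion}
D^C=\sum_{\gamma\in\fX'(F)}D^{C\fX}\circ\gamma\,.
\end{equation}

Let $\Omega$ be any set of finite places. Let $\Lambda\subset\fX(\BA_\Omega)$ and $\Lambda'\subset\fX'(\BA_\Omega)$ be compact open subgroups, each the annihilator of the other under \eqref{pairing}. Suppose that $\eta\in\Xi_\Omega$ is fixed by $\Lambda$ and $\Lambda'$ modulo the span of the vectors $u\zeta-\chi(u)\zeta$, with $u\in C(\BA_\Omega)$ and $\zeta\in\Xi_\Omega$. We claim that
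\begin{equation}\label{balanced}
D^{C\fX}[\eta]=0\iff D^{C\fX'}[\eta]=0\,.
\end{equation}
Assume the left side, and evaluate \eqref{inversion} at $\eta\otimes\xi$. The term indexed by $\gamma$ transforms under $x\in\Lambda$ by $\chi([\gamma_\Omega,x])$, so it is zero unless $\gamma_\Omega\in\Lambda'$. If $\gamma_\Omega\in\Lambda'$, it equals $D^{C\fX}(\eta\otimes\gamma^\Omega\xi)=0$. Thus $D^C[\eta]=0$, and Lemma \ref{further} gives the right side. The converse is symmetric.

For (1), let $\Omega$ be the complement of $S$, and take
\[
\Lambda=\prod_{v\notin S}(\fX(F_v)\cap K_v)\,,\qquad\Lambda'=\prod_{v\notin S}(\fX'(F_v)\cap K_v)\,.
\]
These are mutual annihilators, by \eqref{pairing} and the choice of $\partial_v$. They lie in $P$ and commute with $G_d$, so they fix $g\xi^\circ$. Hence \eqref{balanced} applies.

For (2), choose $\Lambda$ small enough to fix $\eta'$, and let $\eta$ be the average of $\eta'$ over the annihilator $\Lambda'$. Then $\eta$ is fixed by $\Lambda'$. By \eqref{pairing}, it is fixed by $\Lambda$ modulo the span above. Since $D^{C\fX'}$ takes the same values on $\eta\otimes\xi$ and on $\eta'\otimes\xi$, the assertion follows from \eqref{balanced}.
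\end{proof}

The following proposition is the heart of the paper. It removes the restriction on ramification at all but finitely many places.

\begin{prop}\label{propA}
Assume that $\pi$ satisfies $\CH^S_{\le m}$. There are a finite set $\Sigma$ of places outside $S\cup T$, which can be chosen disjoint from any given finite set, and a vector $\eta_\Sigma\in\Xi_\Sigma$, with the following properties. The function $W_{\eta_\Sigma}$ is not identically zero on $H(\BA_\Sigma)$. For every $\xi'\in\Xi^{T\cup\Sigma}$ and every cusp form $\varphi$ on $H(F)A\bs H(\BA)$, the pair $(\xi^\circ_T\otimes\eta_\Sigma\otimes\xi',\varphi)$ is null.
\end{prop}

The second proposition shows that one local vector is enough for automorphy.

\begin{prop}\label{propB}
Let $\Omega$ be a nonempty finite set of finite places and $\eta'\in\Xi_\Omega$. Suppose that $\Delta^{R'}$ vanishes at $\eta'$ and that $U^{R'}$ does not. Then there is an automorphic representation $\pi'$ with $\pi'_v\cong\pi_v$ for all $v\notin\Omega$.
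\end{prop}

We postpone their proofs and first deduce the main results.

\medskip
\textbf{Proof of Theorem \ref{main}.}
Take $\Sigma$ and $\eta_\Sigma$ from Proposition \ref{propA}, and choose a place $v_0\notin S\cup T\cup\Sigma$. Let $\rho$ be an irreducible supercuspidal representation of $H(F_{v_0})$. Let $\phi$ be a matrix coefficient of $\rho$ multiplied by the characteristic function of $\{|\det h|=1\}$, chosen so that the operator $\rho(\check\phi)=\int\phi(h)\rho(h^{-1})\,dh$ is not zero. For $\zeta\in\Xi_{v_0}$ put $\eta_{v_0}=\int\phi(h)\,h\zeta\,dh$. Then
\[
\Psi(s,\eta_{v_0},w)=\Psi(s,\zeta,\rho(\check\phi)w)\,.
\]
The restriction of $W_\zeta$ to $H(F_{v_0})$ can be any Whittaker function of compact support modulo $N_m(F_{v_0})$. So we can choose $\zeta$ such that $W_{\eta_{v_0}}$ is not zero on $H(F_{v_0})$. Set
\[
\Omega=T\cup\Sigma\cup\{v_0\}\,,\qquad\eta=\xi_T^\circ\otimes\eta_\Sigma\otimes\eta_{v_0}\,.
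\]

Let $\xi\in\eta\otimes\Xi^\Omega$. The function $\phi$ and its translates integrate to zero along the unipotent radical of every proper parabolic subgroup. Hence $h\mapsto U^Y(h\xi)$ and $f_\xi$ are cuspidal functions on $H(F)\bs H(\BA)$. By Proposition \ref{propA}, $f_\xi$ is also orthogonal to all cusp forms on each $H(F)\bs H^1t$. Therefore $f_\xi=0$. By Lemma \ref{further},
\[
\Delta^{R'}[h\eta]=0\,,\qquad\forall h\in H(\BA_\Omega)\,.
\]

On the other hand, $W_\eta(h)\ne0$ for some $h\in H(\BA_\Omega)$. Since $U^{N_n}(\xi)=W_\xi(I_n)$, Lemma \ref{further} shows that $U^Y$ does not vanish at $h\eta$. So the cuspidal function $h\mapsto U^Y(h\xi)$ is nonzero for some $\xi\in\eta\otimes\Xi^\Omega$. By the Fourier expansion of \cite{S74}, it has a nonzero Whittaker coefficient. This means that $U^{YN_m}$ does not vanish at $h_1\eta$ for some $h_1\in H(\BA_\Omega)$. By Lemma \ref{further}, neither does $U^{R'}$. Proposition \ref{propB}, with $\eta'=h_1\eta$, now gives an automorphic $\pi'$ which agrees with $\pi$ outside $\Omega$, and in particular on $S$.

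It remains to treat a place $v\in\Omega$ at which $\pi_v$ is unramified. By \cite{L79}, $\pi'$ is a constituent of a representation $I=\otimes I_w$ induced from cuspidal data, and every irreducible constituent of $I$ is automorphic. Repeat the construction with a character $\psi$ unramified at $v$, and with $\Sigma$ and $v_0$ avoiding $v$. We get an automorphic $\pi''$ which agrees with $\pi$ at $v$ and at almost all places. By \cite{JS81}, its cuspidal data are those of $\pi'$, up to order. So $\pi_v$ is a constituent of $I_v$. Replacing $\pi'_v$ by $\pi_v$ at each of these finitely many places gives the required automorphic representation. \qed

\medskip
\textbf{Proof of Corollary \ref{cor}.}
By Theorem \ref{main}, $\pi$ is automorphic. It is thus a constituent of a representation induced from $\tau_1|\det|^{s_1}\otimes\cdots\otimes\tau_l|\det|^{s_l}$, where the $\tau_i$ are unitary cuspidal and unramified outside $S$, and $s_1\le\dots\le s_l$ are real. Suppose that $l\ge2$. Then $\tau_1$ or $\tau_l$ has rank at most $\frac n2$. In the first case, the partial $L$-function
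\[
L^S(s,\pi\times\wt\tau_1)=\prod_iL^S(s+s_i,\tau_i\times\wt\tau_1)
\]
has a pole at $s=1-s_1$. Indeed, the first factor has a pole there and no factor vanishes there (\cite{JS81}, \cite{S81}). Local factors have no zeros, so $L(s,\pi\times\wt\tau_1)$ is not entire, a contradiction. In the second case the same argument applies to $L(s,\wt\pi\times\tau_l)$. Hence $l=1$. \qed

\section{Proof of Proposition \ref{propA}}

For $\beta\in F$, or $\beta\in F_v$, put
\[
\theta(\beta)=I_n+\beta E_{d+1,m+1}\,.
\]
Choose a nonzero $y\in\fo$, whose prime divisors are exactly the places of $T$, such that $\nu(y\fo_v)$, $\ol\nu(y\fo_v)$ and $\theta(y\fo_v)$ fix $\xi_v^\circ$ for every $v\in T$. A generator of a high power of $\prod_{v\in T}\fp_v$ will do. In the first two steps we fix a nonzero $c\in\fo$ with $c\equiv1\bmod y^2$, and we put
\[
x=\frac{c-1}{y}\in y\fo\,,\qquad\beta=\frac yc\,,\qquad\xi_\beta=\theta(\beta)\xi^\circ\in\Xi^S\,.
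\]

\medskip
\textbf{First step.} We show that, for $\xi\in\Xi_S\otimes\xi_\beta$, the Whittaker coefficient of $f_\xi$ satisfies
\begin{equation}\label{thin}
W_{f_\xi}(hg)=0\,,\qquad\forall h\in H(\BA_S)\,,\ \forall g\in G_d(\BA^S)\,.
\end{equation}

Fix $g$. By Lemma \ref{start}, $\Delta^Y[g\xi^\circ]=0$. By Lemmas \ref{further} and \ref{exchange}(1), it follows that $U^R=V^R$ on the space $\Xi_S\otimes g\xi^\circ$. This space is stable under the rational elements $\nu(y)$ and $\ol\nu(x)$, because they commute with $g$ and fix $\xi^\circ$. For $\zeta$ in this space we use the equality $U^R=V^R$ three times:
\begin{align*}
V^R(\nu(y)\ol\nu(x)\zeta)&=U^R(\nu(y)\ol\nu(x)\zeta)=U^R(\ol\nu(x)\zeta)\\
&=V^R(\ol\nu(x)\zeta)=V^R(\zeta)\\
&=U^R(\zeta)=U^R(\nu(\beta)\zeta)\,.
\end{align*}
Since $c=1+xy$, we have
\[
\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}1&0\\x&1\end{pmatrix}
=\begin{pmatrix}1&0\\x/c&1\end{pmatrix}\begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix}\begin{pmatrix}1&\beta\\0&1\end{pmatrix}.
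\]
So the first term of the chain equals $V^R(\nu(\beta)\zeta)$. By \eqref{commute}, we have proved that
\[
(\Delta\circ\nu(\beta))^R[g\xi^\circ]=0\,.
\]

The matrix $\nu(\beta)\theta(\beta)^{-1}$ lies in $P(F)\cap Q(F)$, so $\Delta\circ\nu(\beta)=\Delta\circ\theta(\beta)$. This functional is invariant under $M(F)$. Indeed, $M$ fixes $\theta(\beta)^{-1}e_{m+1}=e_{m+1}-\beta e_{d+1}$, so that $\theta(\beta)M\theta(\beta)^{-1}\subset P\cap Q$. Lemma \ref{exchange}(1) therefore gives $(\Delta\circ\theta(\beta))^{R'}[g\xi^\circ]=0$. Now $\theta(\beta)$ normalizes $R'$, fixes its character and commutes with $g$. Hence $\Delta^{R'}[g\xi_\beta]=0$. By Lemma \ref{further}, $\Delta^{YN_m}[g\xi_\beta]=0$, which is \eqref{thin}.

\medskip
\textbf{Second step.} We separate the cuspidal representations in \eqref{thin}.

For a finite place $v$ and $l\ge1$, put
\[
K'(l)=\{k\in H(\fo_v):\ ke_{d+1}\equiv e_{d+1}\bmod\fp_v^l\}\,.
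\]
For $v\notin S$, let $K'_v=K'(\ord_vc)$ if $v\mid c$, and let $K'_v=H(F_v)\cap K_v$ otherwise. If $v\nmid c$, the component of $\xi_\beta$ at $v$ is $\xi_v^\circ$. If $v\mid c$ and $k\in K'_v$, then $k\theta(\beta)k^{-1}\in\theta(\beta)G_n(\fo_v)$. Thus $\xi_\beta$ is fixed by all the $K'_v$.

Let $\tau$ be a cuspidal representation of $H(\BA)$ trivial on $A$, and let $\sigma=\wt\tau$. For $v\notin S$ and $g_v\in G_d(F_v)$, define $w(g_v)\in\tau_v^{K'_v}$ by
\begin{equation}\label{wg}
\langle z,w(g_v)\rangle=W_z(g_v)\,,\qquad\forall z\in\sigma_v^{K'_v}\,,
\end{equation}
where $W_z$ is the $\psi$-Whittaker function of $z$. We claim that
\begin{equation}\label{nullpair}
\Big(\xi_S\otimes\xi_\beta\,,\ \varphi_S\otimes\bigotimes_{v\notin S}w(g_v)\Big)\ \text{ is null}
\end{equation}
for all $\xi_S\in\Xi_S$, $\varphi_S\in\tau_S$ and $g\in G_d(\BA^S)$.

Let $\xi=\xi_S\otimes\xi_\beta$. Let $K'$ be the product of the $K'_v$ and of compact open subgroups fixing $\xi_S$ at the finite places of $S$. We may assume $\sigma^{K'}\ne0$, as otherwise the claim is clear. Fix $t\in A$, and regard $f(h)=f_\xi(ht)$, $h\in H^1$, as a smooth vector of
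\[
\mathcal L=L^2(H(F)A\bs H(\BA))^{K'}\,.
\]
Since $A\subset H(\BA_S)$, the Whittaker coefficient of $f$ vanishes on $H(\BA_S)G_d(\BA^S)$ by \eqref{thin}. Consider the elements of $\mathcal L$ all of whose convolutions with functions in $C_c^\infty(H(\BA_{S_\infty}))$ have this vanishing property. They form a closed subspace which is stable under $H(\BA_{S_\infty})$ and contains $f$. It therefore contains the $\sigma_\infty$-isotypic component of $f$.

By Harish-Chandra's finiteness theorem \cite{BJ79}, the $\sigma_\infty$-isotypic part of $\mathcal L$ lies in a finite sum of irreducible constituents of the discrete spectrum. The noncuspidal ones have no Whittaker coefficient \cite{MW89}. Let $\sigma=\sigma^{(1)},\dots,\sigma^{(N)}$ be the cuspidal ones with nonzero $K'$-fixed vectors. They are pairwise nonisomorphic \cite{S74}. If $f_i$ is the projection of $f$ to $\sigma^{(i)}$, we obtain
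\begin{equation}\label{finitesum}
\sum_{i=1}^NW_{f_i}=0\quad\text{on }H(\BA_S)G_d(\BA^S)\,.
\end{equation}

By strong multiplicity one \cite{JS81}, we can choose distinct places $v_2,\dots,v_N$ outside $S\cup T$, prime to $c$, with $g_{v_i}=1$ and $\sigma^{(i)}_{v_i}\not\cong\sigma_{v_i}$. By \eqref{shintani}, the values of a normalized spherical Whittaker function at the matrices $\diag(\varpi^l,1,\dots,1)$, $l\ge0$, determine the Satake parameters. So there is such a matrix $p_i$ over $F_{v_i}$ at which the spherical Whittaker functions of $\sigma^{(i)}_{v_i}$ and $\sigma_{v_i}$ take different values $\lambda_i$ and $\lambda'_i$. \emph{Because $d\ge1$, the matrix $p_i$ lies in $G_d(F_{v_i})$.} Apply to \eqref{finitesum} the product over $i\ge2$ of the operators (right translation by $p_i$) $-\lambda_i$, and evaluate at $hg$ with $h\in H(\BA_S)$. The terms with $i\ge2$ disappear, and the first is multiplied by $\prod(\lambda'_i-\lambda_i)\ne0$. Thus $W_{f_1}(hg)=0$ for all $h\in H(\BA_S)$.

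Now pair $f_1\in\sigma_S\otimes\bigotimes_{v\notin S}\sigma_v^{K'_v}$ with $\bigotimes w(g_v)$. By \eqref{wg}, the result is a vector of $\sigma_S$ whose Whittaker function is a multiple of $h\mapsto W_{f_1}(hg)$. That vector is therefore zero, and \eqref{nullpair} follows.

\medskip
\textbf{Third step.} We pass from the vectors in \eqref{nullpair} to arbitrary vectors. For this we need two local lemmas, proved below. In both, $v\notin S\cup T$, the representation $\tau_v$ of $H(F_v)$ is irreducible and generic, $\beta\in F_v$ has order $-l<0$, and $w(g)$ is defined by \eqref{wg} with $K'_v=K'(l)$.

\begin{lem}\label{new}
Suppose that $\tau_v$ has conductor $\fp_v^l$. Then there is $g\in G_d(F_v)$ such that $\Psi(s,\theta(\beta)\xi_v^\circ,w(g))$ is a nonzero constant multiple of $L(s,\pi_v\times\tau_v)$.
\end{lem}

\begin{lem}\label{old}
There are $g\in G_d(F_v)$ and an $H(\fo_v)$-fixed vector $\eta_v\in\Xi_v$, with $W_{\eta_v}$ not identically zero on $H(F_v)$, such that
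\[
\Psi(s,\eta_v,w)\in\BC[q_v^{\pm s}]\,\Psi(s,\theta(\beta)\xi_v^\circ,w(g))
\]
for every unramified $\tau_v$, every $w\in\tau_v$ and every $\beta$ of order $-1$.
\end{lem}

Let $\Sigma$ consist of one prime from each ray class modulo $y^2$, chosen outside $S\cup T$ and outside the given finite set. Put $\eta_\Sigma=\otimes_{v\in\Sigma}\eta_v$, with $\eta_v$ as in Lemma \ref{old}. Let $\xi=\xi^\circ_T\otimes\eta_\Sigma\otimes\xi'$, and let $\varphi$ lie in a cuspidal representation $\tau$. We may assume that $\xi$ and $\varphi$ factor over the places outside $S$.

At each place of $T\cup\Sigma$, the vector $\xi$ is fixed by $H(F_v)\cap K_v$. So $(\xi,\varphi)$ is null if $\tau$ is ramified at such a place. Assume that it is not, and let $\fc$ be the part of the conductor of $\tau$ prime to $S$. There is a prime $\fq\in\Sigma$ such that
\[
\fc\fq=c\fo\,,\qquad c\equiv1\bmod y^2\,.
\]
Apply \eqref{nullpair} with this $c$ and with the components $\xi_S,\varphi_S$ of $\xi,\varphi$. Take $g_v$ from Lemma \ref{new} for $v\mid\fc$, from Lemma \ref{old} for $v=\fq$, and $g_v=1$ elsewhere. We check that, at each $v\notin S$, the integral $\Psi(s,\xi_v,\varphi_v)$ is a $\BC[q_v^{\pm s}]$-multiple of the local integral of the pair in \eqref{nullpair}.

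If $v\nmid c$, then $w(1)$ spans the line $\tau_v^{K'_v}$, because the $K'_v$-fixed Whittaker function of $\sigma_v$ does not vanish at the identity. For $v\in T$ this gives the assertion, since $\xi_v=\xi_v^\circ$ is fixed by $K'_v$. For $v\notin T$ and $v\nmid c$, the integral of the pair in \eqref{nullpair} is a nonzero constant times $L(s,\pi_v\times\tau_v)$, and Theorem \ref{local}(1) applies. The same is true for $v\mid\fc$, by Lemma \ref{new}. For $v=\fq$ the assertion is Lemma \ref{old}.

The two pairs differ at only finitely many places. By Lemma \ref{spread}, $(\xi,\varphi)$ is null. This proves Proposition \ref{propA}, subject to the two lemmas. \qed

\medskip
In their proofs we drop the index $v$, so that $F$ is a local field, and we put $K=H(\fo)$. A direct computation gives
\begin{equation}\label{twist}
W_{\theta(\beta)\xi^\circ}(h)=\psi(\beta h_{m,d+1})\,W^\circ(h)\,,\qquad h\in H(F)\,.
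\end{equation}
Let $K_1(l)\subset K$ be the group of matrices whose last row is congruent to $(0,\dots,0,1)$ modulo $\fp^l$. We recall the theory of the newvector (\cite{JPSS81}, \cite{Ma13}, \cite{Mi14}). Suppose that $\tau$ has conductor $\fp^l$, $l\ge1$. Then so does $\wt\tau$. The space $\tau^{K_1(l)}$ is a line, and $\tau^{K_1(l-1)}=0$. Write $L(s,\tau)=\prod_{j=1}^m(1-\beta_jq^{-s})^{-1}$ with $\beta_m=0$. The Whittaker function $W^{\rm new}$ of a suitably normalized newvector satisfies, for $\mu_m=0$,
\begin{equation}\label{newform}
W^{\rm new}(\varpi^\mu)=\delta_m^{1/2}(\varpi^\mu)\,s_\mu(\beta_1,\dots,\beta_m)
\end{equation}
if $\mu$ is dominant, and $W^{\rm new}(\varpi^\mu)=0$ otherwise.

\begin{proof}[Proof of Lemma \ref{new}]
The image of $K'(l)$ under $k\mapsto{}^tk^{-1}$ is conjugate to $K_1(l)$. Hence $\tau^{K'(l)}$ and $\sigma^{K'(l)}$ are lines, where $\sigma=\wt\tau$. Let $z$ span the second one.

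We first show that $W_z$ is not identically zero on $G_d(F)$. Use Theorem \ref{local}(2) for $G_m\times G_d$, with $W_z$ and the spherical Whittaker function $W''$ of an unramified generic representation of $G_d(F)$. The matrix $\omega_{m,d}$ exchanges the indices $d+1$ and $m$. So the right translate of $\wt W_z$ by $\omega_{m,d}$ is a nonzero multiple of $W^{\rm new}$. The dual integral thus involves
\[
W^{\rm new}\begin{pmatrix}g&0&0\\ x&I_{m-d-1}&0\\ 0&0&1\end{pmatrix}.
\]
This vanishes unless $x$ is integral. Indeed, right invariance under the matrices $I_m+\sum_{i\le d}u_iE_{i,m}$, $u_i\in\fo$, forces the last row of $x$ to be integral. That row can then be removed by right invariance under $K_1(l)$, and we repeat the argument with column $m-1$, and so on. So the dual integral is a positive multiple of
\[
\int_{N_d(F)\bs G_d(F)}W^{\rm new}(g)\,\wt{W''}(g)\,|\det g|^{1-s-\frac{m-d}2}\,dg\,.
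\]
By \eqref{newform}, this is a power series in $q^s$ with nonzero constant term. By the functional equation, $W_z(g)\ne0$ for some $g\in G_d(F)$. For this $g$, the vector $w=w(g)$ spans $\tau^{K'(l)}$.

For $\gamma\in F$, consider the operator
\[
\CT_\gamma=\int_K\psi(\gamma k_{m,d+1})\,\tau(k)\,dk\,.
\]
If $j\ge0$ and $\gamma\fp^j\subset\fo$, its image is fixed by $K_1(j)$. So $\CT_\gamma=0$ for $\ord\gamma>-l$, and $\CT_\beta$ takes values in the line of the newvector. Moreover $\CT_\beta\tau(k)=\CT_\beta$ for $k\in K'(l)$.

We claim that $\CT_\beta\ne0$. Let $z^0$ be a newvector of $\sigma$. For $w'\in\tau$, the function $k\mapsto\langle z^0,\tau(k)w'\rangle$ depends only on the last row of $k$ modulo $\fp^l$. Extend it by zero from the primitive rows to a function $\phi_{w'}$ on $(\fo/\fp^l)^m$. If $\CT_\beta=0$, the Fourier transform of every $\phi_{w'}$ vanishes at $e_{d+1}$. Replacing $w'$ by its $K$-translates, we see that it vanishes at every primitive vector. So $\phi_{w'}$ is invariant under translation by $(\fp^{l-1}/\fp^l)^m$. If $l\ge2$, this makes $z^0$ invariant under $K_1(l-1)$. If $l=1$, then $\phi_{w'}$ is constant and vanishes at the origin, so $z^0=0$. Both are impossible, and the claim follows.

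Hence $W'_{\CT_\beta w}=C\,W^{\rm new}$ with $C\ne0$. By \eqref{twist} and the Iwasawa decomposition,
\[
\Psi(s,\theta(\beta)\xi^\circ,w)=\sum_{\mu\in\BZ^m}\delta_m^{-1}(\varpi^\mu)\,W^\circ(\varpi^\mu)\,W'_{\CT_{\beta\varpi^{\mu_m}}w}(\varpi^\mu)\,q^{-(s-\frac r2)|\mu|}\,,
\]
where $|\mu|=\sum\mu_i$. The terms with $\mu_m<0$ vanish by \eqref{shintani}, and those with $\mu_m>0$ vanish because the operator is zero. By \eqref{shintani}, \eqref{newform} and Cauchy's identity, the sum is
\[
C\sum_\mu s_\mu(\alpha_1,\dots,\alpha_n)\,s_\mu(\beta_1,\dots,\beta_m)\,q^{-s|\mu|}=C\prod_{i,j}(1-\alpha_i\beta_jq^{-s})^{-1}\,.
\]
Since $\Xi$ is induced from unramified characters, this is $C\,L(s,\pi\times\tau)$ \cite{JPSS83}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{old}]
Multiplying $\beta$ by a unit translates $\theta(\beta)\xi^\circ$ by a scalar matrix in $K$, which acts trivially on an unramified $\tau$. So we may fix $\beta$.

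For $\lambda\in(\BC^\times)^m$, let $I(\lambda)$ be the unramified principal series with parameters $\lambda$, realized on a fixed space of functions on $K$. Integration over $K$ identifies its contragredient with $I(\lambda^{-1})$. The Whittaker functionals on $I(\lambda)$ form a line spanned by the Jacquet integral, whose values are Laurent polynomials in $\lambda$ \cite{CS80}. We use it to define Whittaker functions on $I(\lambda)$ and on $I(\lambda^{-1})$.

Let $\sigma_0$ be an irreducible generic representation of conductor $\fp$, for instance one induced from the Steinberg representation of $G_2(F)$ and unramified characters in general position. It has an Iwahori-fixed vector, so it is a quotient of some $I(\lambda_0)$. Take $g$ from Lemma \ref{new} for $\tau_0=\wt\sigma_0$. Define $w_\lambda\in I(\lambda^{-1})^{K'(1)}$ by \eqref{wg}, with $I(\lambda)$ in place of $\sigma$. With $X=q^{-s}$, put
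\[
\Phi(\lambda,X)=\Psi(s,\theta(\beta)\xi^\circ,w_\lambda)\prod_{i,j}(1-\alpha_i\lambda_j^{-1}X)\,.
\]
By \eqref{shintani} and \eqref{twist}, this is a power series in $X$ whose coefficients are Laurent polynomials in $\lambda$. When $I(\lambda)$ is irreducible, the product is $L(s,\pi\times I(\lambda^{-1}))^{-1}$, so $\Phi(\lambda,X)$ is a polynomial in $X$ by Theorem \ref{local}(1). These $\lambda$ form a nonempty Zariski open set, which is not a countable union of proper subvarieties. Hence $\Phi\in\BC[\lambda^{\pm1},X]$.

We show that $\Phi\ne0$. The Whittaker functional of $I(\lambda_0)$ factors through $\sigma_0$. So $w_{\lambda_0}$ lies in the subrepresentation $\tau_0\subset I(\lambda_0^{-1})$, and is a nonzero multiple of the vector $w(g)$ there. By exactness of the twisted Jacquet functor, the Whittaker functional of $I(\lambda_0^{-1})$ is not zero on $\tau_0$. Lemma \ref{new} now gives $\Phi(\lambda_0,X)\ne0$.

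Multiplying $\lambda$ by a scalar twists $I(\lambda)$ by an unramified character. It follows that
\[
\Phi(\lambda,X)=X^{\ord\det g}\,\Phi(X^{-1}\lambda,1)\,.
\]
Let $Z(\lambda)$ be the product of the $\Phi(\lambda',1)$ over the $m!$ permutations $\lambda'$ of $\lambda$. It is a nonzero symmetric Laurent polynomial. For every $\lambda$, $Z(X^{-1}\lambda)$ is a multiple of $\Phi(\lambda,X)$ in $\BC[X^{\pm1}]$.

Every unramified irreducible generic $\tau$ is an irreducible $I(\lambda^{-1})$. The integral $\Psi$ then defines an $H(F)$-map from $\Xi$ to $I(q^{-r/2}X^{-1}\lambda)$. Let $\eta$ be the image of $\xi^\circ$ under the element of the spherical Hecke algebra of $H(F)$ whose Satake transform is $\lambda\mapsto Z(q^{r/2}\lambda)$. Then
\[
\Psi(s,\eta,w)=Z(X^{-1}\lambda)\,\Psi(s,\xi^\circ,w)\,,
\]
and $\Psi(s,\xi^\circ,w)$ is a constant times $L(s,\pi\times\tau)$. Since
\[
\Psi(s,\theta(\beta)\xi^\circ,w_\lambda)=\Phi(\lambda,X)\,L(s,\pi\times\tau)\,,
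\]
we obtain the required divisibility. For general $\lambda$ and spherical $w$, the integral $\Psi(s,\eta,w)$ is not zero. So $W_\eta$ is not identically zero on $H(F)$.
\end{proof}

\section{Proof of Proposition \ref{propB}}

We return to the number field $F$. By Lemma \ref{exchange}(2), applied to $\Delta$ and to $U$, there is $\eta\in\Xi_\Omega$ such that $\Delta^R$ vanishes at $\eta$ and $U^R$ does not. Let $P'\subset P$ be the group of matrices whose rows of indices $b_r=m$ and $a_r=n$ are those of $I_n$. It contains $R$.

\medskip
\textbf{First step.} We construct $\eta^*\in\Xi_\Omega$ such that, for every functional $D$ invariant under $P'(F)$,
\begin{equation}\label{cutoff}
D^R[\eta]=0\iff D[\eta^*]=0\,.
\end{equation}

Let $R^{(j)}$ be the subgroup of $R$ fixing $\CE_j$ pointwise, with the character $\chi$. Then $R^{(1)}=R$ and $R^{(r)}=\{I_n\}$. Let $2\le j\le r$ and $\zeta\in\Xi_\Omega$. It suffices to find $\zeta'$, independent of $D$, such that $D^{R^{(j-1)}}[\zeta]=0$ if and only if $D^{R^{(j)}}[\zeta']=0$.

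Let $\mathcal P$ be the plane spanned by $e_{b_j}$ and $e_{a_j}$. The group $R^{(j-1)}$ is the semidirect product of $R^{(j)}$ and the abelian group of matrices $I_n+z$, $z\in\Hom(\mathcal P,\CE_{j-1})$. Fourier expansion along the latter group gives
\[
D^{R^{(j)}}=\sum_{B\in\Hom(\CE_{j-1},\mathcal P)(F)}D_B\,,
\]
where $D_B$ transforms under $I_n+z$ by $\psi(\tr Bz)$. We have $D^{R^{(j-1)}}=D_{B_0}$, where $B_0$ sends $e_{b_{j-1}}$ to $e_{b_j}$, sends $e_{a_{j-1}}$ to $e_{a_j}$, and kills the other basis vectors.

Embed $\GL(\CE_{j-1})$ in $P'$ by letting it fix the remaining basis vectors. It normalizes $R^{(j)}$ and fixes its character. Hence $D_{B_0\gamma}=D_{B_0}\circ\gamma$ for rational $\gamma\in\GL(\CE_{j-1})$. Let $\gamma_B$ be the endomorphism of $\CE_{j-1}$ obtained from the identity by replacing the rows $b_{j-1},a_{j-1}$ by the two rows of $B$. Then $B_0\gamma_B=B$ and $\gamma_{B_0}=I$.

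Choose a compact open subgroup $\Lambda$ of $\Hom(\CE_{j-1},\mathcal P)(\BA_\Omega)$ so small that $\gamma_B$ is invertible and fixes $\zeta$ whenever $B\in B_0+\Lambda$. Let $\Lambda^\perp$ be its annihilator, with measure $1$, and put
\[
\zeta'=\int_{\Lambda^\perp}\ol\psi(\tr B_0z)\,(I_n+z)\zeta\,dz\,.
\]
Then $D_B(\zeta'\otimes\xi)=0$ unless $B_\Omega\in B_0+\Lambda$. In that case
\[
D_B(\zeta'\otimes\xi)=D_B(\zeta\otimes\xi)=D_{B_0}(\zeta\otimes\gamma_B^\Omega\xi)\,.
\]
So $D_{B_0}[\zeta]=0$ implies $D^{R^{(j)}}[\zeta']=0$. Conversely, the latter implies $D_{B_0}[\zeta']=0$ by Lemma \ref{further}, and hence $D_{B_0}[\zeta]=0$. This proves \eqref{cutoff}.

\medskip
\textbf{Second step.} Define a linear form on $\Xi^\Omega$ by $u(\xi)=U(\eta^*\otimes\xi)$. By \eqref{cutoff} for $D=U$, it is not zero. We show that it is invariant under $G_n(F)\cap J'$ for some compact open subgroup $J'$ of $G_n(\BA_\Omega)$. Here $G_n(F)$ acts on $\Xi^\Omega$ through $G_n(\BA^\Omega)$.

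Let $J$ be a compact open subgroup of $G_n(\BA_\Omega)$ fixing $\eta$ and $\eta^*$. Choose $x\in F^\times$ such that $\gamma_0=\ol\nu(x)$ lies in $J$. Since $\gamma_0$ normalizes $P'$, the functional $D=U-U\circ\gamma_0$ is invariant under $P'(F)$. Since $V\circ\gamma_0=V$, formula \eqref{commute} gives
\[
D^R=\Delta^R-\Delta^R\circ\gamma_0\,.
\]
Both terms vanish at $\eta$. By \eqref{cutoff}, $D[\eta^*]=0$. In other words, $u$ is invariant under $\gamma_0$.

Let $\Gamma$ be the stabilizer of $u$ in $G_n(F)\cap J$. It contains $\gamma_0$ and $P(F)\cap J$. So it contains the stabilizers in $G_n(F)\cap J$ of each of the two linearly independent rows
\[
\ell=(0,\dots,0,1)\,,\qquad\ell'=\ell\gamma_0\,.
\]
Choose a column $w\in F^n$ with $\ell w=1$ and $\ell'w=0$. If $\gamma\in G_n(F)$ is close enough to $I_n$ at the places of $\Omega$, then $\gamma$ and
\[
p=I_n+w(\ell\gamma-\ell)
\]
lie in $J$. We have $\ell'p=\ell'$ and $\ell\gamma p^{-1}=\ell$. Hence $p$ and $\gamma p^{-1}$ lie in $\Gamma$, and so does $\gamma$. This gives the subgroup $J'$.

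\medskip
\textbf{Third step.} By weak approximation, $G_n(\BA)=G_n(F)J'G_n(\BA^\Omega)$. By the second step, the formula
\[
\varphi_\xi(\gamma kg)=u(g\xi)\,,\qquad\gamma\in G_n(F)\,,\ k\in J'\,,\ g\in G_n(\BA^\Omega)\,,
\]
defines a smooth function on $G_n(F)\bs G_n(\BA)$ for each $\xi\in\Xi^\Omega$. The map $\xi\mapsto\varphi_\xi$ is nonzero and commutes with $G_n(\BA^\Omega)$. The representation $\Xi_\infty$ has moderate growth and an infinitesimal character, and $u$ is continuous. So $\varphi_\xi$ is an automorphic form whenever $\xi$ is finite under a maximal compact subgroup at infinity.

Take such a $\xi$ which is a tensor product of generators of the $\Xi_v$, $v\notin\Omega$. Then $\varphi_\xi\ne0$. Let $\pi'$ be an irreducible quotient of the space of automorphic forms generated by $\varphi_\xi$. For $v\notin\Omega$ there is a nonzero map from $\Xi_v$ to $\pi'$, so $\pi'_v$ is a quotient of $\Xi_v$. Therefore $\pi'_v\cong\pi_v$. This proves Proposition \ref{propB} and completes the proof of Theorem \ref{main}. \qed

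\begin{thebibliography}{JPSS83}

\bibitem[BZ77]{BZ77} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $\fp$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\bibitem[BK16]{BK16} A. R. Booker and M. Krishnamurthy, \emph{A converse theorem for $\GL(n)$}, Adv. Math. 296 (2016), 154--180.

\bibitem[BKL20]{BKL20} A. R. Booker, M. Krishnamurthy and M. Lee, \emph{Test vectors for Rankin--Selberg $L$-functions}, J. Number Theory 209 (2020); arXiv:1903.03458.

\bibitem[BLZ26]{BLZ26} A. R. Booker, M. Lee and N. Zubrilina, \emph{Towards a twistless converse theorem}, arXiv:2611.07921.

\bibitem[BJ79]{BJ79} A. Borel and H. Jacquet, \emph{Automorphic forms and automorphic representations}, Proc. Sympos. Pure Math. 33, Part 1 (1979).

\bibitem[CS80]{CS80} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980).

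\bibitem[Ch19]{Ch19} J. Chai, \emph{Bessel functions and local converse conjecture of Jacquet}, J. Eur. Math. Soc. 21 (2019).

\bibitem[C07]{C07} J. W. Cogdell, \emph{$L$-functions and converse theorems for $\GL_n$}, IAS/Park City Math. Ser. 12 (2007), 97--177.

\bibitem[CPS94]{CPS94} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IH\'ES 79 (1994), 157--214.

\bibitem[CPS99]{CPS99} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$, II}, J. Reine Angew. Math. 507 (1999), 165--188.

\bibitem[CF95]{CF95} J. B. Conrey and D. W. Farmer, \emph{An extension of Hecke's converse theorem}, Internat. Math. Res. Notices (1995).

\bibitem[GRS11]{GRS11} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GGS17]{GGS17} R. Gomez, D. Gourevitch and S. Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).

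\bibitem[J09]{J09} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489 (2009).

\bibitem[JLi18]{JLi18} H. Jacquet and B. Liu, \emph{On the local converse theorem for $p$-adic $\GL_n$}, Amer. J. Math. 140 (2018); arXiv:1601.03656.

\bibitem[JLi20]{JLi20} H. Jacquet and B. Liu, \emph{A remark on a converse theorem of Cogdell and Piatetski-Shapiro}, arXiv:1604.02033.

\bibitem[JPSS81]{JPSS81} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).

\bibitem[JPSS83]{JPSS83} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem[KMP06]{KMP06} J. Kaczorowski, G. Molteni and A. Perelli, \emph{Linear independence of $L$-functions}, Forum Math. 18 (2006).

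\bibitem[L79]{L79} R. P. Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. 33, Part 1 (1979).

\bibitem[Ma13]{Ma13} N. Matringe, \emph{Essential Whittaker functions for $\GL(n)$}, Doc. Math. 18 (2013).

\bibitem[Mi14]{Mi14} M. Miyauchi, \emph{Whittaker functions associated to newforms for $\GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014); arXiv:1201.3507.

\bibitem[MW89]{MW89} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[MW95]{MW95} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[S81]{S81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).

\bibitem[S74]{S74} J. Shalika, \emph{The multiplicity one theorem for $\GL_n$}, Ann. of Math. 100 (1974).

\bibitem[Sh76]{Sh76} T. Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $\GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52 (1976).

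\bibitem[W67]{W67} A. Weil, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch Funktionalgleichungen}, Math. Ann. 168 (1967).

\end{thebibliography}

\end{document}
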